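\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\def\d{\mathrm{d}}
\def\sd{\mathsf{d}}
\def\ve{\varepsilon}
\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\VV{\mathbb{V}}
\def\CA{\mathcal{A}}
\def\CD{\mathcal{D}}
\def\CH{\mathcal{H}}
\def\CR{\mathcal{R}}

\begin{document}

\title{Addition formulas and convolution on a compact metric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compact metric spaces that carry an addition formula are classified. We prove that every infinite Delsarte space, and hence every infinite polynomial metric space, is a sphere or a projective space. The same conclusion holds for every compact connected metric space in which the measure of the intersection of two balls depends only on their radii and on the distance between their centers. No group of isometries, smooth structure or bound on the dimension is assumed. The addition formula yields a second order operator, and the lift of this operator to the cone over the space turns the linear functions on the cone into a Euclidean Jordan algebra.
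\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\sd)$ be a compact metric space with a probability measure $\mu$. Fourier analysis on $X$ reduces to analysis in one variable when $L^2(X,\mu)$ splits into finite dimensional subspaces whose reproducing kernels are functions of the distance. The model is the unit sphere, where the kernel of the spherical harmonics of degree $n$ is a Gegenbauer polynomial of degree $n$ in $\la x,y\ra$.

This addition formula is the basis of the linear programming bounds for codes and designs, and for that reason it has been taken as an axiom. The resulting objects are the Delsarte spaces of Neumaier \cite{Neu}, the $Q$-polynomial spaces of Godsil \cite{God} and the polynomial metric spaces of Levenshtein \cite{Lev}; see also \cite{Ban, Blo, BDHSS}. Finite examples are abundant, since every $Q$-polynomial association scheme gives one. The known infinite examples are the compact symmetric spaces of rank one:
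\begin{enumerate}
\item the spheres $\SS^m$, $m\ge1$;
\item the real, complex and quaternionic projective spaces $\mathbb{FP}^m$, $m\ge 2$;
\item the octonionic projective plane.
\end{enumerate}
We call them the \emph{model spaces}. The problem addressed here is whether there are any others.

The list is known to be complete when further structure is given in advance. Wang \cite{Wang} proved this for compact connected spaces whose isometry group is transitive on equidistant pairs of points, and the infinite examples in coding theory are taken from his theorem (cf. \cite{BDHSS}). For compact simply connected Riemannian manifolds, completeness follows from Szab\'o's proof of the Lichnerowicz conjecture \cite{Sza}, because such a manifold is harmonic if the volume of the intersection of two balls depends only on the radii and the distance of the centers \cite{CH}. At the level of one variable, Connett and Schwartz \cite{CS} showed that orthogonal polynomials that are the characters of a hypergroup on an interval are Jacobi polynomials. This leaves a continuum of parameters and does not identify an underlying space. Rigidity results for a prescribed space are given in \cite{Voit}. We know of no classification that starts from the addition formula alone.

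We give such a classification in two steps. Theorem \ref{thm:Delsarte} states that \emph{every infinite Delsarte space is a model space}. Connectedness is not assumed, and only the part of the axiom that concerns the degrees $0$, $1$ and $2$ is used. Theorem \ref{thm:main} removes the assumption that the kernels are polynomials: \emph{if $X$ is connected, is not a point, and $\mu(B(x,r)\cap B(y,s))$ depends only on $r$, $s$ and $\sd(x,y)$, then $X$ is a model space and $\sd$ is an increasing function of its geodesic distance}. Thus the conclusion of Wang's theorem holds without a group, and that of Szab\'o's theorem holds without a manifold.

Our method comes from Xu's study of orthogonal polynomials on a cone \cite{Xu}. Two properties organize that work: an addition formula, which leads to a convolution, and a second order operator whose eigenvalues depend only on the degree. Xu carries them from the ball and the sphere to the cone by making polynomials homogeneous in a new variable $t$. In particular, he shows in \cite[Section 7]{Xu} that the Laplace--Beltrami operator $\Delta_0$ of $\SS^{N-1}$ lifts to the operator
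\begin{equation}\label{eq:Xu}
 t\partial_t^2+(N-1-t)\partial_t+t^{-1}\Delta_0
\end{equation}
on the conic surface, which has the eigenvalue $-n$ in degree $n$ for one particular Laguerre weight. We apply this construction with an unknown space in place of the sphere. Convolution with kernels of small support provides a substitute for $\Delta_0$. For the corresponding Laguerre weight, the analogue of \eqref{eq:Xu} has linear coefficients. These coefficients are the structure constants of a Jordan algebra, and the points of $X$ are its primitive idempotents.

Several other ideas are borrowed. A second order operator is extracted from a product formula in one variable in \cite{CS}. Reading a Jordan product from the logarithm of a Laplace transform goes back to Koecher and Vinberg (see \cite[Chapter III]{FK}), and it underlies characterizations of Wishart laws such as \cite{Cas}; see also the recent paper \cite{CDS}. In the second step we use an argument of Kirchheim and Preiss \cite{KP} on uniformly distributed measures. We also adapt the embedding by eigenfunctions from \cite{Besse}, and Szab\'o's analysis of the zeros of the volume density \cite{Sza}, to a space that is not known to be a manifold.

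Definitions and the required facts on Jordan algebras are collected in the next section. The second order operator is constructed in Section 3 and lifted to the cone in Section 4, where Delsarte spaces are classified. Section 5 derives an addition formula from the condition on intersections of balls. In Section 6 we show that this formula is given by Jacobi polynomials when the space is connected, which proves the second theorem. Disconnected spaces are treated in Section 7.

\section{Preliminary}

Throughout the paper $(X,\sd)$ is a compact metric space, $\mu$ is a Borel probability measure whose support is $X$, and functions on $X$ are real valued. We write $B(x,r)$ for the closed ball and $I=\sd(X\times X)$ for the set of distances. A kernel $k(\sd(x,y))$ with $k\in C(I)$ is called \emph{radial}, and so is the integral operator that it defines on $L^2(X,\mu)$.

\subsection{Distance-regular spaces and Delsarte spaces}

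\begin{defn}
The space $X$ is distance-regular if $\mu(B(x,r)\cap B(y,s))$ depends only on $r$, $s$ and $\sd(x,y)$.
\end{defn}

Equivalently, the image of $\mu$ under $z\mapsto(\sd(x,z),\sd(z,y))$ depends only on $\sd(x,y)$. This says that the composition of two radial operators is radial.

\begin{defn}
Let $c(x,y)=\chi(\sd(x,y))$, where $\chi$ is continuous and strictly increasing on $I$ and $\chi(0)=0$. Then $X$ is a Delsarte space with respect to $c$ if, for all integers $i,j\ge0$, there is a polynomial $f_{ij}$ such that
\begin{equation}\label{eq:Delsarte}
 \int_X c(x,z)^i c(z,y)^j\,\d\mu(z)=f_{ij}(c(x,y)),\qquad \deg f_{ij}\le\min\{i,j\}.
\end{equation}
\end{defn}

Neumaier's definition has $c=\sd^2$. In a polynomial metric space \cite{BDHSS, Lev}, the space $L^2(X,\mu)$ is an orthogonal sum of finite dimensional subspaces with reproducing kernels $Z_n(c(x,y))$, where $Z_n$ is a polynomial of degree $n=0,1,\ldots$. If $X$ is infinite, all degrees occur, and expanding $c^i$ and $c^j$ in the $Z_n$ gives \eqref{eq:Delsarte}.

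Let $\theta$ be the geodesic distance of a model space, scaled so that the diameter is $\pi$. With its invariant measure, the space is distance-regular, and it is a polynomial metric space for $c=1-\cos\theta$. Its kernels are multiples of the Jacobi polynomials $P_n^{(\alpha,\beta)}(\cos\theta)$, where
\begin{equation}\label{eq:ab}
 \alpha=\beta=\tfrac m2-1\ \hbox{ for } \SS^m,\qquad
 \alpha=\tfrac{am}2-1,\quad \beta=\tfrac a2-1\ \hbox{ for } \mathbb{FP}^m,
\end{equation}
and $a=\dim_\RR\mathbb F\in\{1,2,4,8\}$; see \cite{Lev}.

\subsection{Euclidean Jordan algebras}
Our reference is \cite{FK}. Let $J$ be a finite dimensional commutative real algebra with a unit, and write $L_gf=g\circ f$. It is a \emph{Euclidean Jordan algebra} if it has an inner product for which every $L_g$ is self-adjoint, and if $L_g$ commutes with $L_{g\circ g}$ for every $g$. An idempotent $e\ne0$ is \emph{primitive} if the only solutions of $e\circ f=f$ are the multiples of $e$. We need the following facts.

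\begin{enumerate}
\item[(J1)] $J$ is a direct sum of simple ideals \cite[Section III.4]{FK}.
\item[(J2)] If $J$ is simple, its inner product is a multiple of the trace form, so that it is preserved by all automorphisms \cite[Section III.4]{FK}. The automorphism group is transitive on the primitive idempotents \cite[Section IV.2]{FK}.
\item[(J3)] If $J$ is simple and $\dim J>1$, its primitive idempotents form a model space, on which $\|e-e'\|^2$ is a constant multiple of $1-\cos\theta(e,e')$; see \cite{Hir} and \cite[Chapter V]{FK}.
\end{enumerate}

\section{A second order operator on a Delsarte space}

In this section and the next, we assume that $X$ is infinite and that \eqref{eq:Delsarte} holds for $0\le i\le2$ and all $j\ge0$. The case $i=0$ shows that the distribution of $c(x,\cdot)$ under $\mu$ does not depend on $x$. When $X\subset\RR^N$, we denote by $\Pi_n$ the space of restrictions to $X$ of polynomials of degree at most $n$.

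\begin{prop}\label{prop:embed}
After multiplying $c$ by a positive constant, we can identify $X$ with a compact subset of a unit sphere $\SS^{N-1}$ so that $c(x,y)=1-\la x,y\ra$. There are mutually orthogonal spaces $\CH_0,\CH_1,\CH_2$, with $\Pi_n=\CH_0\oplus\cdots\oplus\CH_n$ and with $\CH_1$ consisting of the linear forms, whose reproducing kernels are $Z_n(c(x,y))$ for polynomials $Z_n$ of degree $n$. For every continuous $k$ and $f\in\CH_n$,
\begin{equation}\label{eq:FH}
 \int_X k(c(x,y))f(y)\,\d\mu(y)=f(x)\int_X k(c(x,y))\frac{Z_n(c(x,y))}{Z_n(0)}\,\d\mu(y).
\end{equation}
\end{prop}

\begin{proof}
Let $C_j$ be the operator with kernel $c^j$, and let $\CA_n$ be the span of $C_0,\ldots,C_n$. Since $X$ has a non-isolated point, $c$ takes infinitely many values, and $\dim\CA_n=n+1$. By \eqref{eq:Delsarte}, $\CA_2$ is an algebra of self-adjoint operators, hence commutative, and $\CA_0$ and $\CA_1$ are ideals in it. Such an algebra is spanned by its minimal projections. We obtain mutually orthogonal projections $E_0,E_1,E_2$ such that $E_0,\ldots,E_n$ span $\CA_n$. The kernel of $E_n$ is $Z_n(c)$ with $\deg Z_n=n$. Its range $\CH_n$ consists of continuous functions and has the finite dimension $Z_n(0)$.

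The operator $C_jE_n$ belongs to $\CA_2$ and equals $(C_jE_n)E_n$, so it is a multiple of $E_n$. By the Weierstrass theorem, the same holds with $c^j$ replaced by $k(c)$. Evaluating the kernels on the diagonal determines the multiple and gives \eqref{eq:FH}.

Let $Y_1,\ldots,Y_N$ be an orthonormal basis of $\CH_1$ and let $\Phi=N^{-1/2}(Y_1,\ldots,Y_N)$. Then $\la\Phi(x),\Phi(y)\ra=1-b\,c(x,y)$ with $b\ne0$, so that $\|\Phi(x)-\Phi(y)\|^2=2b\,c(x,y)$. Hence $b>0$ and $\Phi$ is an embedding, and we rescale $c$ to make $b=1$. Every operator in $\CA_n$ now has its range in $\Pi_n$. The kernel $(1+\la x,y\ra)^n$ is a combination, with positive coefficients, of all $x^\gamma y^\gamma$ with $|\gamma|\le n$, so its range is all of $\Pi_n$. Thus $\Pi_n=\CH_0\oplus\cdots\oplus\CH_n$.
\end{proof}

We write $s_x(y)=\la x,y\ra$ and $\sigma=\min_X s_x$. This number is negative, since $s_x$ has mean zero, and it does not depend on $x$. Although $X$ is so far only a compact set, it carries an analogue of the Laplace--Beltrami operator.

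\begin{thm}\label{thm:D}
There is a linear map $D:C^\infty(\RR^N)\to C(X)$, with $Df$ depending only on $f|_X$, and a number $\rho>0$, such that $D$ and $\Gamma(f,g):=\frac12\big(D(fg)-fDg-gDf\big)$ have the following properties.
\begin{enumerate}
\item $\Gamma(f,g)=\sum_{i,j}\Gamma(x_i,x_j)\,\partial_if\,\partial_jg$ and $-\int_X g\,Df\,\d\mu=\int_X\Gamma(f,g)\,\d\mu$.
\item If $f|_X$ attains its maximum or minimum at $x$, or if $f(y)-f(x)=O(\|y-x\|^2)$ for $y\in X$, then $\Gamma(f,g)(x)=0$ for all $g$.
\item $\Gamma(s_x,s_x)=(1-s_x)(s_x-\sigma)$ for all $x\in X$.
\item $Df=-n(n+\rho-1)f$ for $f\in\CH_n$ and $n=0,1,2$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $k_\ve(x,y)=\max\{\ve-c(x,y),0\}$ and $m_\ve=\int_X k_\ve(x,y)c(x,y)\,\d\mu(y)$. This number does not depend on $x$, and it is positive, as we see by taking $x$ non-isolated. Define
$$
 D_\ve f(x)=\frac1{m_\ve}\int_X k_\ve(x,y)\big(f(y)-f(x)\big)\d\mu(y).
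$$
The bilinear form associated with $D_\ve$ is
$$
 \Gamma_\ve(f,g)(x)=\frac1{2m_\ve}\int_X k_\ve(x,y)\big(f(y)-f(x)\big)\big(g(y)-g(x)\big)\d\mu(y),
$$
and $-\int gD_\ve f\,\d\mu=\int\Gamma_\ve(f,g)\,\d\mu$ by the symmetry of $k_\ve$.

By \eqref{eq:FH}, $D_\ve$ acts on $\CH_n$ as a scalar. As $\ve\to0$, this scalar tends to $-\lambda_n:=Z_n'(0)/Z_n(0)$, where $\lambda_0=0$ and $\lambda_1=1$. Hence $D_\ve x_i$ and $\Gamma_\ve(x_i,x_j)$ converge uniformly on $X$. Since $\|x-y\|^2=2c(x,y)$, Taylor's formula gives, uniformly on $X$,
$$
 D_\ve f=\sum_i (D_\ve x_i)\,\partial_if+\sum_{i,j}\Gamma_\ve(x_i,x_j)\,\partial_i\partial_jf+O(\sqrt\ve).
$$
Thus $Df=\lim D_\ve f$ exists and satisfies (1).

If $f|_X$ has an extremum at $x$, then $f(y)-f(x)$ has a fixed sign, so that $\Gamma_\ve(f,f)(x)\le C\sqrt\ve\,|D_\ve f(x)|$. Under the other hypothesis of (2), $\Gamma_\ve(f,f)(x)=O(\ve)$. In both cases $\Gamma(f,f)(x)=0$, and (2) follows from the Cauchy--Schwarz inequality.

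The function $s_x^2$ is a linear combination of the functions $Z_n(1-s_x)\in\CH_n$, $n\le2$. Hence $\Gamma(s_x,s_x)=\frac12D(s_x^2)+s_x^2=q(s_x)$, where $q(u)=-au^2+\cdots$ is a polynomial of degree at most $2$ and $a=\lambda_2/2-1$. By (2), $q(1)=q(\sigma)=0$, so $q(u)=a(1-u)(u-\sigma)$. By (1), $\int q(s_x)\,\d\mu=\int s_x^2\,\d\mu>0$, and therefore $a>0$. We now replace $D$ by $D/a$ and put $\rho=1/a$. This gives (3), and the eigenvalues become $0$, $-\rho$ and $-2(\rho+1)$, which is (4).
\end{proof}

For $X=\SS^{N-1}$ we have $D=\Delta_0$ and $\rho=N-1$.

\section{Jordan structure on the cone over a Delsarte space}

\subsection{The Laguerre operator on the cone}
Consider the cone
$$
 \VV=\{(tx,t):x\in X,\ t\ge0\}\subset\RR^{N+1}.
$$
In the coordinates $(x,t)$ we equip it, following \eqref{eq:Xu}, with the operator and the probability measure
$$
 \CD=t\partial_t^2+(\rho-t)\partial_t+t^{-1}D,\qquad \d\omega=b_\rho\, t^{\rho-1}e^{-t}\,\d t\,\d\mu(x),
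$$
where $b_\rho$ is the normalization constant. The linear forms on $\VV$ are the functions $tf$ with $f\in J:=\Pi_1$. For $f,g\in J$ we define
$$
 f\circ g=fg+\Gamma(f,g),\qquad \tau(f)=\rho\int_Xf\,\d\mu .
$$
These operations describe $\CD$ on the linear forms $F=tf$ and $G=tg$:
$$
 \CD F=\tau(f)-F,\qquad \tfrac12\big(\CD(FG)-F\,\CD G-G\,\CD F\big)=t\,(f\circ g).
$$

The essential point is that $f\circ g\in J$. This is clear if $f$ or $g$ is constant. If $f,g\in\CH_1$, then $f\circ g=\frac12D(fg)+(\rho+1)fg$, and the operator $\frac12D+\rho+1$ annihilates $\CH_2$ and preserves $\Pi_1$. Thus $J$ is a commutative algebra whose unit is the function $1$.

Write $f=f_0+f_1$ with $f_n\in\CH_n$. By Theorem \ref{thm:D},
\begin{equation}\label{eq:ip}
 (f|g):=\tau(f\circ g)=\rho f_0g_0+\rho(\rho+1)\int_Xf_1g_1\,\d\mu,
\end{equation}
which is an inner product on $J$. The next lemma is the integration by parts formula for $\CD$.

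\begin{lem}\label{lem:parts}
If $f,g\in J$ and $\max_X|g|<1$, then
$$
 \int_\VV\big(tf-\tau(f)\big)e^{tg}\,\d\omega=\int_\VV t\,(f\circ g)\,e^{tg}\,\d\omega.
$$
\end{lem}

\begin{proof}
We have $tf-\tau(f)=(t-\rho)f-Df$. Since $(t-\rho)t^{\rho-1}e^{-t}=-(t^\rho e^{-t})'$, integration by parts in $t$ turns the integral of $(t-\rho)fe^{tg}$ into that of $tfg\,e^{tg}$. For fixed $t$, Theorem \ref{thm:D}(1) turns the integral of $-e^{tg}Df$ over $X$ into that of $t\,\Gamma(f,g)e^{tg}$. Adding the two identities proves the lemma.
\end{proof}

\begin{thm}\label{thm:Jordan}
With the inner product \eqref{eq:ip}, $J$ is a Euclidean Jordan algebra. For $g$ near $0$, with $g^{[n]}=L_g^n1$,
\begin{equation}\label{eq:K}
 K(g):=\log\int_\VV e^{tg}\,\d\omega=\sum_{n=1}^\infty\frac{\tau(g^{[n]})}{n}.
\end{equation}
\end{thm}

\begin{proof}
The function $K$ is analytic near $0$. By Lemma \ref{lem:parts}, its differential satisfies $K'(g)(f-L_gf)=\tau(f)$. Hence
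\begin{equation}\label{eq:dK}
 K'(g)f=\sum_{n=0}^\infty\tau(L_g^nf).
\end{equation}
Taking $f=g$ and using Euler's identity for homogeneous polynomials gives \eqref{eq:K}.

Each term in \eqref{eq:dK} is the differential of a homogeneous polynomial in $g$. Its derivative in a direction $h$ is therefore symmetric in $f$ and $h$. The term with $n=2$ is $(g|g\circ f)$, and its derivative is $(h|g\circ f)+(g|h\circ f)$. The symmetry says that $L_g$ is self-adjoint. Since $\tau=(1|\,\cdot\,)$, the term with $n=4$ now equals $(g^{[4]}|f)$. The derivative of the map $g\mapsto g^{[4]}=g\circ(g\circ(g\circ g))$ is
$$
 L_{g^{[3]}}+L_gL_{g\circ g}+2L_g^3,
$$
and this operator must be self-adjoint. Consequently $L_gL_{g\circ g}$ is self-adjoint, which means that its two factors commute.
\end{proof}

\subsection{Classification of Delsarte spaces}
We now locate $X$ inside $J$. For $x\in X$ let
$$
 e_x=\frac{s_x-\sigma}{1-\sigma}\in J.
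$$
The functions $\sqrt N x_i$ are orthonormal in $L^2(X,\mu)$. By \eqref{eq:ip}, $(e_x-e_y|e_x-e_y)$ is thus a fixed positive multiple of $\|x-y\|^2=2c(x,y)$.

\begin{lem}\label{lem:idem}
The algebra $J$ is simple and each $e_x$ is a primitive idempotent. There is a constant $\kappa>0$ such that $f(x)=\kappa(f|e_x)$ for all $f\in J$ and $x\in X$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:D}(3), $\Gamma(e_x,e_x)=e_x(1-e_x)$, that is, $e_x\circ e_x=e_x$. By \eqref{eq:ip}, $f(x)=(f|p_x)$ for
$$
 p_x=\frac1\rho+\frac{N s_x}{\rho(\rho+1)},
$$
which is a linear combination of $e_x$ and $1-e_x$. The function $e_x$ attains its maximum $1$ at $x$, so Theorem \ref{thm:D}(2) gives $(e_x\circ f)(x)=f(x)$ for all $f\in J$. This means that $e_x\circ p_x=p_x$, whence $p_x=\kappa e_x$. Taking $f=e_x$ gives $\kappa^{-1}=(e_x|e_x)=\tau(e_x)$, which does not depend on $x$.

Suppose that $e_x\circ f=f$. For $y\in X$ put $\delta=e_y-e_x$. Since $e_x$ and $e_y$ are idempotents, $\delta=2e_x\circ\delta+\delta\circ\delta$. Taking the inner product with $f$, we obtain
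$$
 f(y)-f(x)=\kappa(f|\delta)=-\kappa(f|\delta\circ\delta)=O(\|y-x\|^2).
$$
By Theorem \ref{thm:D}(2), $(f\circ f)(x)=f(x)^2$, which reads $(f|f)(e_x|e_x)=(f|e_x)^2$. This is equality in the Cauchy--Schwarz inequality, so $f$ is a multiple of $e_x$. Thus $e_x$ is primitive.

Finally, let $u$ be the unit of one of the simple ideals in (J1). The component $u\circ e_x$ of $e_x$ in this ideal is an idempotent fixed by $L_{e_x}$, so it is $0$ or $e_x$. Hence $u(x)=\kappa\,\tau(u\circ e_x)$ is $0$ or $1$ for every $x$. Every point is then an extremum of $u$, so $\Gamma(u,u)=0$ on $X$. Since $\int\Gamma(u,u)\,\d\mu=\rho\int u_1^2\,\d\mu$, the function $u$ is constant. Therefore $u=1$ and $J$ is simple.
\end{proof}

\begin{thm}\label{thm:Delsarte}
Let $X$ be infinite and assume that \eqref{eq:Delsarte} holds for $0\le i\le2$ and all $j\ge0$. Then there is a homeomorphism of $X$ onto a model space that takes $\mu$ to the invariant probability measure and $c$ to a constant multiple of $1-\cos\theta$.
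\end{thm}

\begin{proof}
Let $\tilde\mu$ be the image of $\mu$ under the embedding $x\mapsto e_x$. Integrating in $t$ and using Lemma \ref{lem:idem}, we have, for small $g$,
$$
 e^{K(g)}=\sum_{n=0}^\infty\frac{\rho(\rho+1)\cdots(\rho+n-1)}{n!}\,\kappa^n\int_J(g|e)^n\,\d\tilde\mu(e).
$$
By (J2), an automorphism $A$ of $J$ preserves the inner product and $\tau$. Hence $K(Ag)=K(g)$ by \eqref{eq:K}. Comparing homogeneous terms shows that $A$ preserves all moments of $\tilde\mu$. As $\tilde\mu$ has compact support, $A$ preserves $\tilde\mu$, and hence also its support $\{e_x:x\in X\}$. By the transitivity in (J2), this support is the set of all primitive idempotents and $\tilde\mu$ is the invariant measure. The theorem now follows from (J3).
\end{proof}

\begin{cor}
The infinite Delsarte spaces, and the infinite polynomial metric spaces, are exactly the model spaces with their invariant measures and with a metric that is a continuous, strictly increasing function of $\theta$.
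\end{cor}

\begin{rem}
Results on infinite polynomial metric spaces that have been verified on Wang's list, such as the strengthened Krein condition used for the universal bounds in \cite{BDHSS}, therefore hold for all of them.
\end{rem}

\section{Addition formula on a distance-regular space}

From now on $X$ is distance-regular. Let $\nu$ be the distribution of $\sd(x,\cdot)$ under $\mu$. It does not depend on $x$. Its support is $\{\sd(x,z):z\in X\}$ for each $x$, and so it equals $I$.

\begin{lem}\label{lem:transport}
Let $\sd(x,y)=\sd(x',y')$. For every chain $x=z_0,z_1,\ldots,z_k=y$ in $X$, there is a chain $x'=z_0',z_1',\ldots,z_k'=y'$ with $\sd(z'_{i-1},z'_i)=\sd(z_{i-1},z_i)$ for all $i$.
\end{lem}

\begin{proof}
The set $\{(\sd(x,z),\sd(z,y)):z\in X\}$ is the support of a measure that depends only on $\sd(x,y)$. This is the case $k=2$. In general, apply this case to the chain $x,z_1,y$ and use induction.
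\end{proof}

\begin{prop}\label{prop:addition}
The space $L^2(X,\mu)$ is an orthogonal sum of finite dimensional spaces $\CH_0,\CH_1,\ldots$ of continuous functions, on each of which every radial operator acts as a scalar. The reproducing kernel of $\CH_n$ is $N_n\varphi_n(\sd(x,y))$, where $N_n=\dim\CH_n$, $\varphi_n\in C(I)$, $\varphi_n(0)=1$ and $\varphi_0=1$. The linear span $\CR$ of the $\varphi_n$ is closed under pointwise multiplication and is dense in $C(I)$.
\end{prop}

\begin{proof}
The radial operators form an algebra $\CA$ of compact self-adjoint operators, which is therefore commutative. The normalized kernels $\max\{\ve-\sd,0\}$ form an approximate identity, so no nonzero function is annihilated by all of $\CA$. Hence the joint eigenspaces $\CH_n$ of $\CA$ span $L^2$, have finite dimension and consist of continuous functions. One of them, $\CH_0$, is the range of the kernel $1$.

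Let $A\in\CA$ act as the identity on $\CH_n$, and write its kernel as $a_x(y)$. The projection $P$ onto the eigenspace of $A$ for the eigenvalue $1$ is a norm limit of polynomials $p_j(A)$. The kernels $\la p_j(A)a_x,a_y\ra_{L^2}$ of $Ap_j(A)A\in\CA$ converge uniformly, so $P=APA\in\CA$. The range of $P$ is a finite sum of joint eigenspaces, and the algebra $P\CA$ separates them. Thus the projection $E_n$ onto $\CH_n$ belongs to $\CA$. Its trace gives $\varphi_n(0)=1$, and the Cauchy--Schwarz inequality gives $|\varphi_n|\le1$.

The kernel $\varphi_m(\sd)\varphi_n(\sd)$ is radial and has finite rank. It is therefore a finite combination of the $E_l$, so $\varphi_m\varphi_n\in\CR$. If $A,T\in\CA$ have the eigenvalues $a_n,t_n$ on $\CH_n$, then $ATA$ has the kernel $\sum a_n^2t_nN_n\varphi_n(\sd)$. The series converges uniformly because $\sum a_n^2N_n<\infty$. As $A$ runs through the approximate identity, these kernels converge uniformly to that of $T$. Hence $\CR$ is dense.
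\end{proof}

At this stage the order of $\CH_1,\CH_2,\ldots$ is arbitrary. An orthonormal basis of $\CH_n$, divided by $\sqrt{N_n}$, defines a map $\Phi_n$ from $X$ to a unit sphere with
\begin{equation}\label{eq:Phi}
 \la\Phi_n(x),\Phi_n(y)\ra=\varphi_n(\sd(x,y)).
\end{equation}
In particular, $\Phi_n(x)=\Phi_n(y)$ if and only if $\varphi_n(\sd(x,y))=1$.

\section{Jacobi polynomials on a connected distance-regular space}

In this section $X$ is distance-regular and connected and has more than one point, so that $I=[0,\delta]$ with $\delta>0$. We show that $X$ is a Delsarte space.

\subsection{Embedding and geodesic distance}

\begin{lem}\label{lem:algebraic}
The space $X$ can be identified with a real algebraic subset of some $\RR^N$ so that $\la x,y\ra=\varphi(\sd(x,y))$ with $\varphi\in\CR$. Every function in every $\CH_n$ is then the restriction of a polynomial.
\end{lem}

\begin{proof}
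Suppose that $\varphi_1(r)=1$ for some $r>0$. Fix $x$ and let
$$
 W=\{z\in X:\Phi_1(z)=\Phi_1(y)\hbox{ for some $y$ with }\sd(x,y)<r\}.
$$
Points at distance $r$ from $x$ have the same image as $x$. We may thus replace $<$ by $\le$ in the definition, and $W$ is closed. Let $z\in W$, with $y$ as in the definition, and let $z'$ be close to $z$. Lemma \ref{lem:transport}, applied to the chain $y,z,z'$ and the pair $(z',y)$, gives a point $y'$ with
$$
 \sd(z',y')=\sd(y,z),\qquad \sd(y',y)=\sd(z,z').
$$
Then $\Phi_1(z')=\Phi_1(y')$ and $\sd(x,y')<r$, so $W$ is open. Hence $W=X$ and $\varphi_1(I)=\varphi_1([0,r])$. Since $\varphi_1$ is not constant, this cannot hold for arbitrarily small $r$.

Thus $\varphi_1<1$ on some interval $(0,r_1)$. For each $r\in[r_1,\delta]$, the density of $\CR$ gives an $n$ with $\varphi_n(r)<1$. By compactness, $(\Phi_1,\ldots,\Phi_M)$ is injective for some $M$. We identify $X$ with its image and take $\varphi=\varphi_1+\cdots+\varphi_M$. The space $\Pi_k$ is the range of the radial kernel $(1+\la x,y\ra)^k$, so it is a sum of some of the $\CH_n$. Since polynomials are dense, each $\CH_n$ lies in some $\Pi_k$.

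For the algebraicity we follow \cite{KP}. The distribution of $\|y-\cdot\|^2$ under $\mu$ is the same for all $y\in X$, and its support contains $0$. Let $m_k$ be its moments. If $y\in\RR^N$ satisfies the polynomial equations $\int\|y-z\|^{2k}\d\mu(z)=m_k$ for all $k$, then $\|y-\cdot\|^2$ has this same distribution, which forces $y\in X$. Hence these equations define $X$.
\end{proof}

Every nonempty real algebraic set has a nonempty relatively open subset that is a smooth submanifold of $\RR^N$ \cite[Section 3.3]{BCR}. We fix such a subset $U\subset X$. Its dimension $m$ is positive, since $X$ has no isolated points.

\begin{lem}\label{lem:geodesic}
Any two points of $X$ are joined by a curve in $X$ of least Euclidean length. This length equals $R(\sd(x,y))$, where $R$ is finite, continuous and strictly increasing on $I$.
\end{lem}

\begin{proof}
Let $\ell_\ve(x,y)$ be the infimum of $\sum\|z_i-z_{i-1}\|$ over chains in $X$ from $x$ to $y$ whose steps have Euclidean length at most $\ve$, and let $\ell=\sup_\ve\ell_\ve$. Every curve in $X$ from $x$ to $y$ has length at least $\ell(x,y)$. If $\ell(x,y)$ is finite, the Arzel\`a--Ascoli theorem, applied to polygonal lines, gives a curve in $X$ of that length. By Lemma \ref{lem:transport}, $\ell=R(\sd)$ for a function $R:I\to[0,\infty]$.

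Along an arbitrarily short smooth arc in $U$, the distance $\sd$ from the initial point takes all sufficiently small values. Hence $R(r)\to0$ as $r\to0$. By the triangle inequality and connectedness, $\ell$ is finite and continuous on $X\times X$. Thus $R$ is finite and continuous.

Suppose that $a<b$ and $R(a)\ge R(b)$. Then the minimum of $R$ on $[a,\delta]$ is attained at some $r>a$. Take $x,y$ with $\sd(x,y)=r$, and take $y'\ne y$ close to $y$ on a shortest curve from $x$ to $y$. Then $\sd(x,y')>a$ and $\ell(x,y')<R(r)$, a contradiction.
\end{proof}

We may therefore replace $\sd$ by $\ell$, and regard $\varphi$ and the $\varphi_n$ as functions of the new distance. After a dilation of $\RR^N$ we have $I=[0,\pi]$. Near each point of $U$, $\sd$ is now the Riemannian distance of the submanifold $U$.

\subsection{The differential equation for the kernels}
By a \emph{trigonometric sum} we mean a finite linear combination, with scalar or vector coefficients, of functions $e^{i\xi r}$ with $\xi\in\RR$. The first part of the next proof is the classical description of screw lines \cite{vNS}.

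\begin{lem}\label{lem:trig}
Each $\varphi_n$ extends to an even trigonometric sum. There is a continuous function $h:\RR\to[0,\pi]$, equal to the identity on $[0,\pi]$, such that $\varphi_n(r)=\varphi_n(h(r))$ for all $n$ and all $r\in\RR$.
\end{lem}

\begin{proof}
Let $\gamma:[0,\pi]\to X$ be a shortest curve of unit speed between two points at distance $\pi$, and let $V$ be its linear span. Then $\la\gamma(s),\gamma(t)\ra=\varphi(|s-t|)$. The vectors $\int\eta(t)\gamma(t)\,\d t$ with $\eta\in C_c^\infty(0,\pi)$ span $V$. Their inner products with $\gamma(s)$ are convolutions with $\eta$, hence smooth in $s$. Thus $\gamma$ is smooth, and
$$
 \la\gamma'(s),\gamma(t)\ra=-\la\gamma(s),\gamma'(t)\ra.
$$
This identity shows that $\gamma(s)\mapsto\gamma'(s)$ extends to a well defined skew-symmetric operator $B$ on $V$. Hence $\gamma(s)=e^{sB}\gamma(0)$, and we use this formula to define $\gamma$ on $\RR$. The extended curve is analytic and $X$ is algebraic, so the curve stays in $X$.

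Since $\Phi_n$ is a polynomial map, $\la\Phi_n(\gamma(0)),\Phi_n(\gamma(r))\ra$ is a trigonometric sum, and it extends $\varphi_n$. The identity $\la\Phi_n(\gamma(s)),\Phi_n(\gamma(t))\ra=\varphi_n(t-s)$ holds for $0\le s\le t\le\pi$. By analyticity it holds for all $s$ and $t$, so $\varphi_n$ is even. By \eqref{eq:Phi} we can take $h(r)=\sd(\gamma(0),\gamma(r))$.
\end{proof}

\begin{lem}\label{lem:ode}
There are a trigonometric sum $\Theta\not\equiv0$, nonnegative on $\RR$, and real numbers $\lambda_n$, nonzero for $n\ge1$, such that
\begin{equation}\label{eq:ode}
 \varphi_n''+\frac{\Theta'}{2\Theta}\,\varphi_n'+\lambda_n\varphi_n=0.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathrm{vol}$ be the Riemannian measure of $U$, and let $v_m$ be the volume of the unit ball in $\RR^m$. For $f\in C_c(U)$, Fubini's theorem gives, as $r\to0$,
$$
 \nu([0,r])\int_U f\,\d\mathrm{vol}=\int_X\int_{B(x,r)\cap U}f\,\d\mathrm{vol}\,\d\mu(x)=v_mr^m\Big(\int_X f\,\d\mu+o(1)\Big).
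$$
Hence $\mu$ is a positive multiple of $\mathrm{vol}$ on $U$.

The mean over balls of radius $r$ acts on $\CH_n$ as a scalar, since its kernel is a bounded pointwise limit of radial kernels. At $x\in U$, the mean of a smooth function $f$ is $f(x)+r^2\Delta f(x)/(2m+4)+o(r^2)$, where $\Delta$ is the Laplace--Beltrami operator of $U$. Fix $x_0\in U$ and apply this to $f=\varphi_n(\sd(x_0,\cdot))\in\CH_n$, which is smooth on $U$ by Lemma \ref{lem:algebraic}. As $f(x_0)=1$, we obtain $\Delta f=-\lambda_nf$ on $U$ with $\lambda_n=-\Delta f(x_0)$.

Fix a unit tangent vector $v$ at $x_0$. In geodesic polar coordinates, the last equation is \eqref{eq:ode} for small $r>0$, where $\Theta(r)$ is the square of the volume density at $\exp_{x_0}(rv)$. Thus $\Theta$ is the Gram determinant of the $m-1$ derivatives of $\exp_{x_0}(rv)\in\RR^N$ with respect to $v$ on the unit sphere, and $\Theta=1$ if $m=1$.

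Choose a real polynomial $P$ with simple, purely imaginary roots such that $P(\partial_r)\varphi=0$. For every unit vector $w$, the geodesic $\eta(r)=\exp_{x_0}(rw)$ satisfies $\la\eta(r),\eta(t)\ra=\varphi(r-t)$ for small $r$ and $t$. The vector $P(\partial_r)\eta(r)$ lies in the span of these $\eta(t)$ and is orthogonal to all of them, so it vanishes. The derivatives of $\eta$ with respect to $w$ satisfy the same equation, and hence are trigonometric sums in $r$. Their Gram determinant $\Theta$ is then a nonnegative trigonometric sum, and \eqref{eq:ode} holds identically by analytic continuation.

If $\lambda_n=0$, then $\Theta(\varphi_n')^2$ is constant. It vanishes at $0$, so $\varphi_n$ is constant and $n=0$.
\end{proof}

\begin{prop}\label{prop:Jacobi}
There are $\alpha,\beta\ge-\frac12$ such that, after renumbering,
$$
 \varphi_n(r)=P_n^{(\alpha,\beta)}(\cos r)\big/P_n^{(\alpha,\beta)}(1),\qquad n=0,1,2,\ldots.
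$$
\end{prop}

\begin{proof}
We first prove periodicity. Let $\psi=\varphi_1$ and $L=\partial_r^2+\frac{\Theta'}{2\Theta}\partial_r$. Since $\CR$ is an algebra and $L\CR\subset\CR$, the function $(\psi')^2=\frac12L(\psi^2)-\psi L\psi$ belongs to $\CR$. By Lemma \ref{lem:trig},
$$
 \psi(r)=\psi(h(r)),\qquad \psi'(r)^2=\psi'(h(r))^2 .
$$
On a small interval $(\pi,\pi+\ve)$ we have $\psi'(r)\ne0$, and hence $\psi'(h(r))\ne0$. By the inverse function theorem, $h$ is smooth there and $h'=\pm1$. Since $h\le\pi=h(\pi)$, we must have $h(r)=2\pi-r$ on this interval. By analyticity, $\varphi_n(r)=\varphi_n(2\pi-r)$ for all $r$. An even, $2\pi$-periodic trigonometric sum is a polynomial in $\cos r$, so $\varphi_n(r)=p_n(\cos r)$.

By \eqref{eq:ode}, $\Theta'/\Theta$ is odd and $2\pi$-periodic. Hence $\Theta(-r)$ and $\Theta(r+2\pi)$ are constant multiples of $\Theta(r)$. The constants are $1$, because the three functions are nonnegative and have the same supremum. Thus $\Theta(r)=q(\cos r)$ for a polynomial $q$. Let $S$ consist of $\pm1$ and the complex zeros of $q$. In the variable $u=\cos r$, equation \eqref{eq:ode} becomes
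\begin{equation}\label{eq:Fuchs}
 p_n''+\sum_{z\in S}\frac{\kappa_z}{u-z}\,p_n'+\frac{\lambda_n}{1-u^2}\,p_n=0,
 \qquad \sum_{z\in S}\frac{\kappa_z}{u-z}=\frac{q'}{2q}+\frac{u}{u^2-1},
\end{equation}
where every $\kappa_z\ge\frac12$.

Next we locate $S$ by a convexity argument, as in \cite{Sza}. Let $T$ be the set of complex zeros of the nonconstant polynomial $p_1$. A zero of order $k\ge1$ at $z\in S$ would give $k(k-1)+\kappa_zk=0$ in \eqref{eq:Fuchs}. Hence $T\cap S=\emptyset$, and the zeros of $p_1$ are simple, being regular points of the equation. Evaluating \eqref{eq:Fuchs} at $w\in T$, and taking its residue at $z\in S\setminus\{\pm1\}$, we obtain respectively
$$
 \sum_{w'\in T\setminus\{w\}}\frac2{w-w'}+\sum_{z'\in S}\frac{\kappa_{z'}}{w-z'}=0,
 \qquad \sum_{w'\in T}\frac1{z-w'}=0.
$$
A relation $\sum a_j/(\zeta-\zeta_j)=0$ with $a_j>0$ expresses $\zeta$, after complex conjugation, as a convex combination of the $\zeta_j$. Therefore the only extreme points of the convex hull of $S\cup T$ are $\pm1$, and $S\subset[-1,1]$.

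Let $r_0$ be the first zero of $\Theta$ in $(0,\pi)$, or $r_0=\pi$ if there is none. On $(0,r_0)$ we have $(\sqrt\Theta\,\varphi_n')'=-\lambda_n\sqrt\Theta\,\varphi_n$. The function $\sqrt\Theta\,\varphi_n'$ vanishes at both ends, since $\varphi_n'(0)=\varphi_n'(\pi)=0$. Hence
$$
 \int_0^{r_0}\varphi_n\sqrt\Theta\,\d r=0=\int_I\varphi_n\,\d\nu,\qquad n\ge1.
$$
As $\CR$ is dense in $C(I)$, the measure $\nu$ is a multiple of $\sqrt\Theta\,\d r$ restricted to $[0,r_0]$. Its support is $[0,\pi]$, so $r_0=\pi$ and $S=\{\pm1\}$.

Thus \eqref{eq:Fuchs} is the Jacobi equation with $\alpha=\kappa_1-1$ and $\beta=\kappa_{-1}-1$, and each $p_n$ is a multiple of a Jacobi polynomial. No degree is repeated, since the $p_n$ are distinct and $p_n(1)=1$. No degree is missing, since their span is dense in $C[-1,1]$.
\end{proof}

\subsection{Classification of connected spaces}

\begin{thm}\label{thm:main}
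Let $(X,\sd)$ be a compact connected metric space with more than one point, and let $\mu$ be a Borel probability measure with support $X$. The following are equivalent.
\begin{enumerate}
\item $\mu(B(x,r)\cap B(y,s))$ depends only on $r$, $s$ and $\sd(x,y)$.
\item There is a homeomorphism of $X$ onto a model space that takes $\mu$ to the invariant probability measure and $\sd$ to a continuous, strictly increasing function of $\theta$.
\end{enumerate}
\end{thm}

\begin{proof}
Model spaces are two-point homogeneous, so (2) implies (1). Assume (1), and let $\ell=R(\sd)$ be the distance of Lemma \ref{lem:geodesic}, scaled to have diameter $\pi$. By Propositions \ref{prop:addition} and \ref{prop:Jacobi}, $X$ is an infinite polynomial metric space with respect to $c=1-\cos\ell$. Theorem \ref{thm:Delsarte} identifies $(X,\mu)$ with a model space on which $1-\cos\ell$ is a multiple of $1-\cos\theta$. Both functions have the maximum $2$, so $\ell=\theta$ and $\sd=R^{-1}(\theta)$.
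\end{proof}

\begin{rem}
It follows that the only parameters in Proposition \ref{prop:Jacobi} are those in \eqref{eq:ab}. The theorem also contains the compact case of \cite{Wang}, since the invariant measure of a compact two-point homogeneous space satisfies (1).
\end{rem}

\section{Generalization to disconnected spaces}

Connectedness cannot simply be omitted from Theorem \ref{thm:main}. Every finite symmetric association scheme is distance-regular for a suitable metric, and so is the ring of $p$-adic integers. These examples are totally disconnected. In every other case the components can be identified.

\begin{thm}
A compact distance-regular space is either totally disconnected or has finitely many components. In the second case, the components are mutually isometric, and each of them, with the normalized restriction of $\mu$, is as in Theorem \ref{thm:main}(2).
\end{thm}

\begin{proof}
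Two points of a compact metric space lie in the same component if and only if they are joined by chains with arbitrarily small steps. By Lemma \ref{lem:transport}, this depends only on their distance. Let $I_0\subset I$ be the set of such distances. For every $x$, the set $I_0$ is the image of the component of $x$ under $\sd(x,\cdot)$. Hence $I_0=[0,\delta_0]$, and the component of $x$ is $B(x,\delta_0)$. If $\delta_0=0$, the space is totally disconnected.

Let $\delta_0>0$. The components have the same positive measure, so there are finitely many. If $x$ and $y$ lie in a component $C$, then
$$
 C\cap B(x,r)\cap B(y,s)=B(x,\min\{r,\delta_0\})\cap B(y,s).
$$
Thus $C$ is distance-regular, and Theorem \ref{thm:main} applies to it.

The same identity shows that the composition of radial kernels defines the same product on $C(I_0)$ for all components. They therefore have the same minimal idempotents, and so the same functions $\varphi_n$. Exactly one of these is strictly monotone, namely the Jacobi polynomial of degree one, and it determines $\cos\theta$ as a function of $\sd$. The common distribution of $\sd$ then determines $(\alpha,\beta)$, which determines the model space by \eqref{eq:ab}.
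\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban}
E. Bannai,
On extremal finite sets in the sphere and other metric spaces,
in \textit{Algebraic, Extremal and Metric Combinatorics 1986},
London Math. Soc. Lecture Note Ser. \textbf{131}, Cambridge University Press, 1988.

\bibitem{Besse}
A. L. Besse,
\textit{Manifolds all of whose Geodesics are Closed},
Springer, Berlin, 1978.

\bibitem{Blo}
A. Blokhuis,
\textit{Few-distance Sets},
CWI Tract \textbf{7}, Amsterdam, 1984.

\bibitem{BCR}
J. Bochnak, M. Coste and M.-F. Roy,
\textit{Real Algebraic Geometry},
Springer, Berlin, 1998.

\bibitem{BDHSS}
P. Boyvalenkov, P. Dragnev, D. Hardin, E. Saff and M. Stoyanova,
Energy bounds for codes in polynomial metric spaces,
arXiv:1804.07462.

\bibitem{Cas}
M. Casalis,
Les familles exponentielles \`a variance quadratique homog\`ene sont des lois de Wishart sur un c\^one sym\'etrique,
\textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{312} (1991), 537--540.

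\bibitem{CDS}
F. Catrina, A. Derdzinski and A. I. Stan,
Explicit descriptions of all 1-Meixner random vectors,
arXiv:2610.15226.

\bibitem{CS}
W. C. Connett and A. L. Schwartz,
Product formulas, hypergroups, and the Jacobi polynomials,
\textit{Bull. Amer. Math. Soc.} \textbf{22} (1990), 91--96.

\bibitem{CH}
B. Csik\'os and M. Horv\'ath,
On the volume of the intersection of two geodesic balls,
\textit{Differential Geom. Appl.} \textbf{29} (2011), 567--576.

\bibitem{FK}
J. Faraut and A. Kor\'anyi,
\textit{Analysis on Symmetric Cones},
Oxford University Press, New York, 1994.

\bibitem{God}
C. D. Godsil,
Polynomial spaces,
\textit{Discrete Math.} \textbf{73} (1988/89), 71--88.

\bibitem{Hir}
U. Hirzebruch,
\"Uber Jordan-Algebren und kompakte Riemannsche symmetrische R\"aume vom Rang 1,
\textit{Math. Z.} \textbf{90} (1965), 339--354.

\bibitem{KP}
B. Kirchheim and D. Preiss,
Uniformly distributed measures in Euclidean spaces,
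\textit{Math. Scand.} \textbf{90} (2002), 152--160.

\bibitem{Lev}
V. I. Levenshtein,
Designs as maximum codes in polynomial metric spaces,
\textit{Acta Appl. Math.} \textbf{29} (1992), 1--82.

\bibitem{Neu}
A. Neumaier,
\textit{Combinatorial configurations in terms of distances},
Memorandum 81-09, Eindhoven University of Technology, 1981.

\bibitem{vNS}
J. von Neumann and I. J. Schoenberg,
Fourier integrals and metric geometry,
\textit{Trans. Amer. Math. Soc.} \textbf{50} (1941), 226--251.

\bibitem{Sza}
Z. I. Szab\'o,
The Lichnerowicz conjecture on harmonic manifolds,
\textit{J. Differential Geom.} \textbf{31} (1990), 1--28.

\bibitem{Voit}
M. Voit,
Continuous association schemes and hypergroups,
\textit{J. Aust. Math. Soc.} \textbf{106} (2019), 361--426.

\bibitem{Wang}
H.-C. Wang,
Two-point homogeneous spaces,
\textit{Ann. of Math.} \textbf{55} (1952), 177--191.

\bibitem{Xu}
Y. Xu,
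Orthogonal polynomials and Fourier orthogonal series on a cone,
\textit{J. Fourier Anal. Appl.} \textbf{26} (2020), Paper No. 36.

\end{thebibliography}
\end{document}
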